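\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{exam}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}\newcommand{\fp}{\mathfrak p}\newcommand{\fa}{\mathfrak a}
\newcommand{\bmu}{{\bar\mu}}\newcommand{\Fq}{\mathbb F_q}\newcommand{\bZ}{\mathbb Z}
\newcommand{\hG}{\check G}\newcommand{\hH}{\check H}\newcommand{\hT}{\check T}
\newcommand{\tH}{\tilde H}\newcommand{\tW}{\tilde W}\newcommand{\Wa}{W_{\rm af}}
\newcommand{\bG}{\mathbf G}\newcommand{\bJ}{\mathbf J}\newcommand{\bI}{\mathbf I}
\newcommand{\bT}{\mathbf T}\newcommand{\bP}{\mathbf P}\newcommand{\bK}{\mathbf K}
\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}\newcommand{\cL}{\mathcal L}
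\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}\newcommand{\cZ}{\mathcal Z}\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}\newcommand{\HH}{\mathbb H}\newcommand{\one}{\mathbf 1}
\newcommand{\sD}{\mathsf D}\newcommand{\sE}{\mathsf E}\newcommand{\sB}{\mathsf B}\newcommand{\sP}{\mathsf P}
\newcommand{\pH}{{}^p\mathrm H}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\IC}{IC}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Geometric Satake equivalences for arbitrary ramified characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every smooth character of the compact torus of a split reductive $p$-adic group, we identify the associated Hecke category with the Iwahori--Hecke category of an endoscopic group, twisted by an explicit $3$-cocycle. We deduce a geometric Satake equivalence which recovers the possibly disconnected centralizer of the character in the dual group. There is no restriction on the depth, the characteristic or the residue characteristic. In particular, we prove the geometric form of the ramified Satake isomorphism conjectured by Kamgarpour and Schedler.
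\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem we study}
Let $F$ be a non-Archimedean local field, $\cO$ its ring of integers, $\fp$ the maximal ideal, and $\Fq$ the residue field, of characteristic $p$. Fix a connected split reductive group $G$ with split maximal torus $T$, roots $\Delta$ and Weyl group $W$. Our coefficient field is $\Lambda=\overline{\mathbb Q}_\ell$, with $\ell\ne p$, and $\hG\supset\hT$ is the dual group over $\Lambda$.

A smooth character $\bmu:T(\cO)\to\Lambda^\times$ amounts to a homomorphism $\check\mu:\cO^\times\to\hT$, the inertial parameter of the corresponding principal series. Let $W_\bmu\subseteq W$ be its stabilizer, and put
\[
\hH=Z_{\hG}\bigl(\check\mu(\cO^\times)\bigr).
\]
When $\bmu$ is strongly parabolic and $p$ avoids a list of small primes, Kamgarpour and Schedler \cite{KS2} construct a pair $(K,\mu)$ whose Hecke algebra is $\Lambda[\hT/W_\bmu]$. For these characters $\hH$ is a Levi subgroup, and this algebra is its representation ring. Behind their theorem lies the following question.

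\begin{prob}\label{p:main}
For arbitrary $\bmu$, describe the monoidal category of sheaves on the loop group of $G$ which categorifies the Hecke algebra of $\bmu$, and recover the category $\Rep(\hH)$ from it.
\end{prob}

We solve this problem for all $F$, $G$ and $\bmu$ as above.

\subsection{History}
For $\bmu=1$, the group $\hG$ is recovered by the geometric Satake equivalence of Lusztig, Ginzburg, Beilinson--Drinfeld and Mirkovi\'c--Vilonen \cite{MV}, extended to mixed characteristic by Zhu \cite{Zhu17}. The Iwahori--Hecke category was described by Bezrukavnikov \cite{Bez}.

At the level of functions, Roche \cite{Roche} constructed a type $(J,\mu)$ for each $\bmu$ and identified its Hecke algebra with that of an endoscopic group, provided that $p$ is not small. Dat \cite{Dat} showed, for all $p$, that parahoric induction from a minimal Levi subgroup is compatible with parabolic induction.

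Kamgarpour and Schedler \cite{KS1} solved Problem \ref{p:main} for regular characters in equal characteristic, again excluding small $p$. In \cite[\S1.4]{KS1} they conjectured that Roche's isomorphism lifts to an equivalence of derived categories, that the ramified Satake isomorphism lifts to an equivalence of categories of perverse sheaves, and that convolution with these sheaves preserves perversity.

The later progress mostly concerns tame characters. Lusztig and Yun \cite{LY} proved the endoscopic equivalence for finite Hecke categories, Li \cite{Li} treated the neutral block for loop groups, and Dhillon, Li, Yun and Zhu \cite{DLYZ} treated all blocks. Comparisons between equal and mixed characteristic at Iwahori level are due to Bando \cite{Bando} and Yun--Zhu \cite{YZ}. For positive depth and $p$ not too small, one aims to reduce to depth zero on a twisted Levi subgroup; see the account of the work of Xia and of Yang in \cite[\S1.1]{DLYZ}.

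At small primes there is no Levi subgroup to reduce to. For instance, wild characters of order $p$ give the following centralizers.
\[
\begin{array}{|c|c|c|c|c|}\hline
G&\mathrm{Sp}_{2n}&\mathrm F_4&\mathrm G_2&\mathrm E_8\\\hline
p&2&2&3&5\\\hline
\hH&\mathrm O_{2n}&\mathrm{Spin}_9&\mathrm{SL}_3&(\mathrm{SL}_5\times\mathrm{SL}_5)/\mu_5\\\hline
\end{array}
\]
Our method does not pass through depth zero, and it treats all primes at once.

\subsection{The Hecke category}
Put $\mu_\alpha=\bmu\circ\alpha^\vee$ and $\Delta_H=\{\alpha\in\Delta\mid\mu_\alpha=1\}$. The split group $H$ with torus $T$ and roots $\Delta_H$ is dual to $\hH^\circ$. We have $W_\bmu=W_H\rtimes C$, where $C\simeq\pi_0(\hH)$ is the stabilizer of the positive roots of $H$. Let $\tH=H\rtimes C$, with $C$ acting by pinned automorphisms. Let $\cH(\tH)$ be the bounded constructible derived category of sheaves on the loop group of $\tH$ over $\overline{\mathbb F}_q(\!(t)\!)$, equivariant on both sides for an Iwahori subgroup of $H$. It is graded by $\Omega=\pi_1(H)\rtimes C$.

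The elements of $\hH$ preserving a pinning of $\hH^\circ$ form an extension of $C$ by $Z(\hH^\circ)$. Let $\zeta$ be a normalized $2$-cocycle for this extension. Since $\pi_1(H)$ is the character group of $Z(\hH^\circ)$, we can define a $3$-cocycle on $\Omega$ by
\begin{equation}\label{e:kappa}
\kappa(\lambda_1c_1,\lambda_2c_2,\lambda_3c_3)=\bigl\langle c_1c_2\lambda_3,\ \zeta(c_1,c_2)\bigr\rangle .
\end{equation}
We write $\cH(\tH)^\kappa$ for $\cH(\tH)$ with its associativity constraint multiplied by $\kappa$. More precisely, it is the diagonal part of the $\Omega\times\Omega$-graded category $\cH(\tH)\otimes\mathrm{Vect}_\Omega^\kappa$.

We show in \S\ref{s:groups} that Roche's formula for $(J,\mu)$ makes sense for every $p$. The group $J$ comes from a connected subgroup $\bJ$ of the loop group $\bG$ over $\overline{\mathbb F}_q$, and $\mu$ comes from a multiplicative local system $\cM$ on $\bJ$. Let $\cH$ be the bounded constructible derived category of sheaves on $\bG$ which are $(\bJ,\cM)$-equivariant on both sides, with the convolution $*$. In both $\cH$ and $\cH(\tH)$, the simple perverse sheaves $\IC_w$ are indexed by $\tW_\bmu=X^\vee\rtimes W_\bmu$, where $X^\vee$ is the cocharacter lattice.

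\begin{theorem}\label{t:hecke}
For every $F$, $G$ and $\bmu$, there is a $\Lambda$-linear monoidal equivalence of stable $\infty$-categories
\[
\cH\simeq\cH(\tH)^\kappa .
\]
It is exact for the perverse t-structures and sends $\IC_w$ to $\IC_w$. On semisimple complexes it commutes with Frobenius. The class of $\kappa$ has order at most two.
\end{theorem}

This is the first conjecture recalled above, corrected by the twist. If $\hH$ is connected, the twist is trivial. Combining the theorem with \cite[Theorem 1]{Bez}, we then obtain a monoidal equivalence of triangulated categories
\[
\cH\simeq D^b\mathrm{Coh}^{\hH}\bigl(\tilde{\mathcal N}\times^L_{\check{\mathfrak h}}\tilde{\mathcal N}\bigr),
\]
where $\tilde{\mathcal N}$ is the Springer resolution for $\hH$.

\begin{exam}
Regard $\Omega$ as the stabilizer in $\tW_\bmu$ of an alcove of $H$, and suppose that it contains an involution $x\mapsto\lambda-x$. By \S\ref{s:assoc}, the restriction of $\kappa$ to this involution is the sign $\prod(-1)^{\langle\alpha,\lambda\rangle}$, the product being over the positive roots outside $\Delta_H$. Let $G$ be adjoint of type $\mathrm E_7$ over $\mathbb F_2(\!(t)\!)$, and let $\check\mu$ map onto $\hT[2]$. Then $H=T$, and a minuscule $\lambda$ gives $(-1)^{27}$. So the twist cannot be omitted.

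The sign is also $-1$ in a tame case: take $\hG=(\mathrm{Sp}_4\times\mathrm{SL}_2)/\pm1$, let the image of $\check\mu$ be generated by $(\mathrm{diag}(i,i,-i,-i),\mathrm{diag}(i,-i))$, and let $\lambda$ be the highest weight of the tensor product of the standard representations. Here our formula disagrees with the statement in \cite[\S1]{DLYZ} that the cocycle is always trivializable in depth zero. No result of that paper is used below.
\end{exam}

\subsection{Satake equivalences}
Let $w_0$ be the longest element of $W_H$, of length $\nu$. Let $\cS\subset\cH$ consist of the direct sums of those $\IC_w$ for which $w$ is longest in $W_HwW_H$. Following Lusztig \cite{Lus}, we use the truncated convolution $\cF\circledast\cG=\pH^\nu(\cF*\cG)$.

\begin{theorem}\label{t:satake}
For every $F$, $G$ and $\bmu$, there is a monoidal equivalence
\[
(\cS,\circledast)\simeq\Rep(\hH^\circ)\rtimes C,
\]
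where the categorical action of $C$ is the one defined by the extension $\hH$. The object $\bigoplus_{c\in C}\IC_{w_0c}$ has an algebra structure whose category of bimodules in $\cS$ is monoidally equivalent to $\Rep(\hH)$. In particular, $\cS\simeq\Rep(\hH)$ if $\hH$ is connected.
\end{theorem}

\subsection{Central families}
Let $\cW$ be the bounded constructible derived category of right $(\bJ,\cM)$-equivariant sheaves on $\bG$. It geometrizes $\mathrm{ind}_J^{G(F)}\mu$. Recall from \cite{KS2} that $\bmu$ is \emph{strongly parabolic} with standard Levi subgroup $L$ if $W_\bmu=W_L$ and $\Delta_L\subseteq\Delta_H$. In this case $H=L$.

\begin{theorem}\label{t:central}
\begin{enumerate}
\item[(i)] For every $\bmu$, there is a monoidal functor $\cZ:\Rep(\hH^\circ)\to\cH$ such that $\IC_{w_0}*\cZ(V)$ is the object of $\cS$ attached to $V$, and $-*\cZ(V)$ is t-exact on $\cW$.
\item[(ii)] Let $\bmu$ be strongly parabolic, with $p$ arbitrary. Then $K=JL(\cO)$ is a group, and $\cM$ extends to a multiplicative local system on $\bK$. The $(\bK,\cM)$-bi-equivariant perverse sheaves on $\bG$ form a monoidal category under convolution. It is equivalent to $\Rep(\check L)$, with Frobenius acting trivially, and it acts on the category of all right $(\bK,\cM)$-equivariant perverse sheaves.
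\end{enumerate}
\end{theorem}

Part (ii) proves the other two conjectures recalled above. Taking traces of Frobenius recovers the isomorphism of \cite{KS2}, now for every $p$.

The proofs rest on an arrangement of hyperplanes in the apartment, obtained by shifting the walls of each root by half the depth of $\mu_\alpha$. Each chamber gives a pair like $(J,\mu)$. Crossing a wall is an equivalence unless the wall belongs to $H$. This reduces all the geometry to computations in $\mathrm{SL}_2$, which are insensitive to $p$.

\subsection{Further directions}
Our equivalences are monoidal; we do not construct a commutativity constraint by fusion. We also do not treat ramified groups. It would be interesting to make Theorem \ref{t:hecke} compatible with twisted Frobenius structures and to take categorical traces, as Zhu \cite{Zhu25} does in depth zero. This should reach wildly ramified blocks outside the principal series.

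\section{Compact open subgroups in arbitrary residue characteristic}\label{s:groups}

\subsection{Conventions}
Fix a uniformizer $t$, the valuation $v$ with $v(t)=1$, and a pinning of $G$. Choose root homomorphisms $u_\alpha$ such that each pair $u_{\pm\alpha}$ comes from a map $\mathrm{SL}_2\to G$. Let $N=N_G(T)$. The group $\tW=N(F)/T(\cO)=X^\vee\rtimes W$ acts on $\fa=X^\vee\otimes\mathbb R$, with $t^{-\lambda}$ translating by $\lambda$. For $w=\lambda\bar w$ put $\dot w=t^{-\lambda}n_{\bar w}$, where $n_{\bar w}$ is the Tits lift.

Let $r_\alpha\geq0$ be the least integer such that $\mu_\alpha$ is trivial on $1+\fp^{r_\alpha+1}$. The set of affine functions
\[
\Sigma=\{\alpha+n-r_\alpha/2\mid\alpha\in\Delta,\ n\in\bZ\}
\]
is stable under $\tW_\bmu$ and under negation. Their zero sets are the \emph{walls}. Those with $\alpha\in\Delta_H$ are the \emph{$H$-walls}; they form the usual affine arrangement of $H$. A point is \emph{generic} if it lies on no wall and on no hyperplane $\alpha\in\bZ$. For $x\in\fa$ put
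\[
f_x(\alpha)=\lceil r_\alpha/2-\alpha(x)\rceil,\qquad U_{\alpha,x}=u_\alpha(\fp^{f_x(\alpha)}),\qquad J_x=\langle T(\cO),U_{\alpha,x}\mid\alpha\in\Delta\rangle .
\]
If $x$ is generic, then $f_x(\alpha)+f_x(-\alpha)=r_\alpha+1$, and $J_x$ lies in the Iwahori subgroup $I_x$ of $x$. Fix a generic dominant point $x_0$ close to $0$. Then $J=J_{x_0}$ is given by Roche's formula.

\subsection{The subgroups $J_x$}
The function $f_x$ need not be concave for small $p$. The next lemma shows that the structure constants compensate for this.

\begin{lemma}\label{l:comm}
For $x\in\fa$ and roots $\alpha\neq\pm\beta$, the commutator $[U_{\alpha,x},U_{\beta,x}]$ lies in the group generated by the $U_{\gamma,x}$ with $\gamma=i\alpha+j\beta$ and $i,j>0$.
\end{lemma}

\begin{proof}
Write $[u_\alpha(a),u_\beta(b)]=\prod u_\gamma(C_\gamma a^ib^j)$, and let $r=\max(r_\alpha,r_\beta)$. It suffices to show that $r_\gamma\le r+2v(C_\gamma)$ whenever $C_\gamma\ne0$ in $F$.

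We have $|\gamma|^2\gamma^\vee=i|\alpha|^2\alpha^\vee+j|\beta|^2\beta^\vee$. In the root systems of rank two, $\gamma^\vee\in\bZ\alpha^\vee+\bZ\beta^\vee$ unless $\alpha,\beta$ are short and $\gamma$ is long. In that case Chevalley's formulas give $C_\gamma=\pm|\gamma|^2/|\alpha|^2$. So $C_\gamma\gamma^\vee\in\bZ\alpha^\vee+\bZ\beta^\vee$ in all cases, and $\mu_\gamma^{C_\gamma}$ is trivial on $1+\fp^{r+1}$. For a positive integer $d$ we have $(1+dy)^d=1+d^2(y+y^2h(y))$ with $h\in\bZ[y]$. By Hensel's lemma, every element of $1+C_\gamma^2\fp^{r+1}$ is therefore a $C_\gamma$-th power in $1+\fp^{r+1}$.
\end{proof}

We will use the identity
\begin{equation}\label{e:sl2}
u_{-\alpha}(b)u_\alpha(a)=u_\alpha\bigl(\tfrac a{1+ab}\bigr)\,\alpha^\vee(1+ab)^{-1}\,u_{-\alpha}\bigl(\tfrac b{1+ab}\bigr).
\end{equation}

\begin{lemma}\label{l:decomp}
Let $x$ be generic. For any positive system, $J_x=U_x^-T(\cO)U_x^+$, where $U_x^\pm$ is the product, in any order, of the $U_{\alpha,x}$ with $\pm\alpha>0$. The character $\bmu$ extends to a character $\mu_x$ of $J_x$ which is trivial on every $U_{\alpha,x}$.
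\end{lemma}

\begin{proof}
The sets $U_x^\pm$ are groups by Lemma \ref{l:comm}. Let $T'\subseteq\ker\bmu$ be generated by the groups $\alpha^\vee(1+\fp^{r_\alpha+1})$. By \eqref{e:sl2}, the set $S=U_x^-T'U_x^+$ is unchanged when the positive system is replaced by an adjacent one. So it does not depend on the positive system. It is then stable under left multiplication by $T'$ and by every $U_{\alpha,x}$, hence a group. It is normalized by $T(\cO)$ and meets $T(\cO)$ in $T'$.
\end{proof}

\subsection{Intertwining}
The following replaces Roche's computation of the intertwining. The representation $\rho$ in its proof is Dat's parahoric induction of $\bmu$, and its uniqueness and independence of the positive system go back to \cite[\S2]{Dat}.

\begin{proposition}\label{p:intertwine}
Let $x,y$ be generic and $g\in G(F)$. If $\mu_x$ and ${}^g\mu_y$ agree on $J_x\cap gJ_yg^{-1}$, then $g\in J_x\dot wJ_y$ for a unique $w\in\tW_\bmu$.
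\end{proposition}

\begin{proof}
Identify $\Lambda$ with $\mathbb C$. Let $\mathscr A$ be the group algebra of the quotient of $I_x$ by a deep Moy--Prasad subgroup, and let $e_x\in\mathscr A$ be the idempotent of $\mu_x$. For a positive system $\Pi$ with unipotent group $U_\Pi$, let $a_\Pi$ be the idempotent of the character of $T(\cO)(I_x\cap U_\Pi)$ inflated from $\bmu$.

By the Iwahori decomposition, $a_\Pi\mathscr Aa_{-\Pi}$ is spanned by $a_\Pi a_{-\Pi}$, and this element has trace $1$ in the regular representation. It is therefore nonzero in exactly one irreducible representation $\rho_\Pi$. There the projections $a_{\pm\Pi}$ have rank one, and
\begin{equation}\label{e:dim}
\dim\rho_\Pi\cdot\tr\rho_\Pi(a_\Pi a_{-\Pi})=1 .
\end{equation}

Let $\alpha$ be simple for $\Pi$, let $\Pi'=s_\alpha\Pi$, and let $b_\pm$ be the analogous idempotents for $T(\cO)(I_x\cap U_{\pm\alpha})$. By \eqref{e:sl2}, $(b_+b_-)^2$ is $b_+b_-$ times the average of $\mu_\alpha(1+ab)^{\pm1}$ over $a\in\cO$ and $b\in\fp$. This average is $q^{-r_\alpha}$. The root groups of $\Pi\smallsetminus\{\alpha\}$ generate a subgroup of $I_x$ normalized by $I_x\cap U_{\pm\alpha}$, and so do their opposites. Hence
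\[
(a_\Pi a_{\Pi'})^2=q^{-r_\alpha}a_\Pi a_{\Pi'},\qquad a_\Pi a_{-\Pi}=q^{r_\alpha}\,b_+a_{\Pi'}a_{-\Pi'}b_- .
\]
The second equation shows that $\rho=\rho_\Pi$ is independent of $\Pi$. For a minimal gallery $\Pi=\Pi_0,\dots,\Pi_n=-\Pi$ we have $a_\Pi a_{-\Pi}=a_{\Pi_0}\cdots a_{\Pi_n}$. For orthogonal projections of rank one, $\tr(aa')=\|aa'\|^2$, and the norms multiply along such a product. The first equation and \eqref{e:dim} thus give
\[
\dim\rho=\prod_{\alpha\in\Pi}q^{r_\alpha}=[I_x:J_x].
\]
Since $a_\Pi a_{-\Pi}=a_\Pi e_xa_{-\Pi}$, the representation $\rho$ contains $\mu_x$. Hence $\rho=\mathrm{Ind}_{J_x}^{I_x}\mu_x$. It follows that $e_x$ is conjugate in $\mathscr A$ to a multiple of $a_\Pi a_{-\Pi}$, for every $\Pi$.

Now let $g\in I_xnI_y$ with $n\in N(F)$. Put $y'=ny$, and define $e'$ and $a'_\Pi$ using $y'$ and the character ${}^n\bmu$. The number of intertwining double cosets in $I_xnI_y$ is the dimension of $e_xC^\infty(I_xI_{y'})e'$. This equals the dimension of $a_\Pi a_{-\Pi}C^\infty(I_xI_{y'})a'_\Pi a'_{-\Pi}$. Choose $\Pi$ such that $y'-x$ is dominant. Then
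\[
I_xI_{y'}=(I_x\cap U_{-\Pi})\,T(\cO)\,(I_{y'}\cap U_\Pi),
\]
so the dimension is at most one, and it is zero unless ${}^n\bmu=\bmu$. If ${}^n\bmu=\bmu$, then $n$ itself intertwines, because Lemma \ref{l:decomp} shows that $J_x\cap J_{y'}$ is generated by $T(\cO)$ and subgroups of root groups. Uniqueness follows from the Bruhat decomposition.
\end{proof}

\section{Wall crossing}\label{s:walls}

\subsection{Recollections on twisted equivariant sheaves}
We work with perfect schemes over $\overline{\mathbb F}_q$, so that the loop group $\bG$ and its flag varieties are available in both equal and mixed characteristic \cite{Zhu17,BS}. For the six operations and convolution at the level of $\infty$-categories, see \cite{Zhu25}. We write $\bT$, $\bJ_x$, $\bI_x$ for the connected groups attached to $T(\cO)$, $J_x$, $I_x$.

The Lang isogeny of $\bT$ turns $\bmu$ into a multiplicative local system $\cL$. Its trace function over a finite unramified extension of $F$ is $\bmu\circ\mathrm{Nm}$. This character has the same $r_\alpha$ and the same stabilizer, so \S\ref{s:groups} applies to it. Let $\cM_x$ be the pullback of $\cL$ along the projection $\bJ_x\to\bT$ given by Lemma \ref{l:decomp}. All its trace functions are characters, so it is multiplicative by Chebotarev's theorem.

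For generic $x,y$, let ${}_x\cH_y$ be the category of bounded constructible complexes on $\bG$, supported on finitely many Iwahori double cosets, which are equivariant for $(\bJ_x,\cM_x)$ on the left and $(\bJ_y,\cM_y)$ on the right. As in \cite{LY}, this is a direct summand of the equivariant category for finite central covers of the two groups. Convolution is taken with compact supports, so
\[
(\cF*\cG)_g=R\Gamma_c\bigl(\bG/\bJ_y,\ h\mapsto\cF_h\otimes\cG_{h^{-1}g}\bigr).
\]
The unit $\one$ is $\cM_x$, placed in degree zero. Perversity refers to $\bG/\bJ_y$. We have $\cH={}_{x_0}\cH_{x_0}$.

\begin{lemma}\label{l:relevant}
The stalks of objects of ${}_x\cH_y$ vanish outside the orbits $\bJ_x\dot w\bJ_y$ with $w\in\tW_\bmu$. The category on each of these orbits is $D^b_c(BT)$.
\end{lemma}

\begin{proof}
Suppose that a stalk at $g$ is nonzero. We may take $g$ rational over a finite unramified extension. The local system $\cM_x\otimes{}^g\cM_y^{-1}$ is geometrically trivial on the identity component of $\bJ_x\cap g\bJ_yg^{-1}$. It has finite order, so its trace function on the whole group is trivial over a suitable larger extension. Now apply Proposition \ref{p:intertwine}. The stabilizer $\bJ_x\cap\bJ_{wy}$ of $\dot w$ is an extension of $T$ by a connected pro-unipotent group, and the two local systems agree on it.
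\end{proof}

Let $\sD_{xy}\in{}_x\cH_y$ be the extension by zero of the rank one local system on $\bJ_x\bJ_y$ with stalk $\Lambda$ at $1$. The quotient $\bJ_x\bJ_y/\bJ_y$ is an affine space whose dimension $d(x,y)$ is the number of walls separating $x$ and $y$. For $n\in N(F)$ fixing $\bmu$, let $\delta_n\in{}_{ny}\cH_y$ be the translate of $\one$ by $n$. It is invertible, and it conjugates $\sD_{xy}$ into $\sD_{nx,ny}$. Put $R=\End^\bullet(\one)=H^\bullet(BT)$. This ring acts on every object on the left and on the right. The two actions agree on $\sD_{xy}$, and on $\delta_{\dot w}$ they differ by $w$.

\subsection{Crossing one wall}

\begin{lemma}\label{l:wall}
Let $x,y,z$ be generic.
\begin{enumerate}
\item[(i)] If no wall separates $y$ from both $x$ and $z$, then $\sD_{xy}*\sD_{yz}\simeq\sD_{xz}$.
\item[(ii)] If $x$ and $y$ are separated by exactly one wall, which is not an $H$-wall, then $\sD_{xy}*\sD_{yx}\simeq\one[-2]$.
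\item[(iii)] If they are separated by exactly one wall, which is an $H$-wall, then $\bP=\langle\bJ_x,\bJ_y\rangle$ satisfies $\bP/\bJ_x\simeq\mathbb P^1$, and $\cM_x$ extends to a multiplicative local system on $\bP$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose a positive system for which $z-x$ is dominant. Then $\mathbf U_x^-\supseteq\mathbf U_y^-\supseteq\mathbf U_z^-$, and the reverse inclusions hold for $\mathbf U^+$. So $\bJ_x\bJ_y/\bJ_y=\mathbf U_x^-/\mathbf U_y^-$ and $\bJ_y\bJ_z/\bJ_z=\mathbf U_y^-/\mathbf U_z^-$. The convolution map is a bijection onto $\mathbf U_x^-/\mathbf U_z^-=\bJ_x\bJ_z/\bJ_z$.

For (ii) and (iii), let $\pm\alpha$ be the gradient of the wall, and choose a positive system in which $\alpha$ is simple. Let $\bP^\alpha$ be generated by $\bT$ and the four groups $\mathbf U_{\pm\alpha,x}$, $\mathbf U_{\pm\alpha,y}$. Let $\mathbf U'^\pm$ be the products of the remaining root subgroups of $\bJ_x$; they are the same for $\bJ_y$. By Lemma \ref{l:comm}, $\bP^\alpha$ normalizes $\mathbf U'^\pm$. Hence $\bP=\langle\bJ_x,\bJ_y\rangle$ equals $\mathbf U'^-\bP^\alpha\mathbf U'^+=\bP^\alpha\bJ_x$.

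(ii) The convolution is supported on $\bP$, and its stalk at $1$ is $R\Gamma_c(\mathbb A^1)=\Lambda[-2]$. If $r_\alpha>0$, then \eqref{e:sl2} shows that $\bP$ lies in the big cell. So $\bP$ meets the normalizer of the torus only in $\bT$, and Lemma \ref{l:relevant} finishes the proof.

If $r_\alpha=0$, then $\bP^\alpha$ is a parahoric subgroup of a Levi subgroup of semisimple rank one, and $\bP/\bJ_x\simeq\mathbb P^1$. There is one further orbit, that of the reflection. We have
\[
\begin{pmatrix}1&0\\-b&1\end{pmatrix}\begin{pmatrix}0&1\\-1&0\end{pmatrix}=\begin{pmatrix}0&1\\-1&-b\end{pmatrix},
\]
and this matrix is a product of an upper and a lower triangular matrix exactly when $b\ne0$, with torus component $\alpha^\vee(-b)^{-1}$. So the stalk at the reflection is the compactly supported cohomology of $\mathbb G_m$ with coefficients in the Kummer sheaf of $\mu_\alpha^{\pm1}\ne1$. It vanishes.

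(iii) Here $r_\alpha=0$, so again $\bP/\bJ_x\simeq\mathbb P^1$. Let $\mathbf S$ be the parahoric subgroup for $\mathrm{SL}_2$ which maps to $\bP^\alpha$. The multiplication $\mathbf S\times\bJ_x\to\bP$ is a torsor under an Iwahori subgroup of $\mathbf S$, on which $\cM_x$ becomes trivial since $\mu_\alpha=1$. So $\Lambda\boxtimes\cM_x$ descends to a right $(\bJ_x,\cM_x)$-equivariant local system $\cM_P$ on $\bP$. On $\bP\times\bP$, the local system $\mathrm{mult}^*\cM_P\otimes\mathrm{pr}_2^*\cM_P^{-1}$ descends to $\bP\times\mathbb P^1$. As $\mathbb P^1$ is proper and simply connected, it is a pullback from the first factor, and therefore equals $\mathrm{pr}_1^*\cM_P$.
\end{proof}

Let $m(x,y)$ be the number of walls other than $H$-walls which separate $x$ and $y$, and put $\sE_{xy}=\sD_{xy}[m(x,y)]$. Then
\begin{equation}\label{e:EE}
\sE_{xy}*\sE_{yz}\simeq\sE_{xz}\quad\text{if no $H$-wall separates $y$ from both $x$ and $z$.}
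\end{equation}
Indeed, by (i) we may assume that a single wall separates $y$ and $z$. If it does not separate $y$ from $x$, apply (i). If it does, write $\sE_{xy}=\sE_{xz}*\sE_{zy}$ and apply (ii).

\subsection{Standard objects}\label{ss:standard}
Let $A$ be the alcove of $H$ containing $x_0$, and let $(\Wa,S)$ be the affine Weyl group of $H$ with the reflections in the walls of $A$. The stabilizer of $A$ in $\tW_\bmu$ is identified with $\Omega$, and $\tW_\bmu=\Wa\rtimes\Omega$. The length $l(w)$ counts the $H$-walls between $x_0$ and $wx_0$. Put
\[
\sE_w=\sE_{x_0,wx_0}*\delta_{\dot w}\in\cH .
\]
This is the extension by zero of a shifted local system on $\bJ\dot w\bJ$, an orbit of dimension $l(w)+m(x_0,wx_0)$ modulo $\bJ$. Let $\nabla_w$ be the corresponding $*$-extension. We write $\cF_w$ for the stalk of $\cF$ at $\dot w$, shifted so that $(\sE_w)_w=\Lambda$. By Lemma \ref{l:relevant}, the $\sE_w$ generate $\cH$, as do the $\nabla_w$. Moreover, $\Hom^\bullet(\sE_v,\nabla_w)$ is $R$ for $v=w$ and zero otherwise.

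For $s\in S$, choose a generic $x\in A$ next to the wall of $s$. Tensoring with $\cM_P$ identifies the objects of ${}_x\cH_x$ supported on $\bP$ with ordinary sheaves on $\bJ_x\backslash\bP/\bJ_x$, compatibly with convolution. Put $\sB_s=\sE_{x_0x}*\cM_P*\sE_{xx_0}$. The usual computations on $\mathbb P^1$, conjugated by the invertible object $\sE_{x_0x}$, give triangles
\begin{equation}\label{e:triangles}
\sE_s\to\sB_s\to\one,\qquad\one[-2]\to\sB_s\to\sE_s^{-1}[-2],
\end{equation}
and isomorphisms $\sE_s*\sB_s\simeq\sB_s*\sE_s\simeq\sB_s[-2]$. They also show that $\sB_s$ has dual $\sB_s[2]$, that $\End^\bullet(\sB_s)=R\otimes_{R^s}R$, and that the composite $\one[-2]\to\sB_s\to\one$ is a nonzero multiple of the root of $s$.

By \eqref{e:EE}, $\sE_w*\sE_v\simeq\sE_{wv}$ when the lengths add. In particular, every $\sE_w$ is invertible. The stalk of $\sE_v*\sE_{w^{-1}}$ at $1$ is zero for $v\ne w$, and is $\Lambda[-2l(w)]$ for $v=w$. Computing morphisms from the $\sE_v$, we conclude that
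\[
\nabla_w\simeq\sE_{w^{-1}}^{-1}[-2l(w)].
\]
So the $\nabla_w$ also multiply when the lengths add, and the last term of \eqref{e:triangles} is $\nabla_s$. For $w<ws$ we obtain triangles and isomorphisms
\begin{equation}\label{e:rules}
\begin{aligned}
&\sE_{ws}\to\sE_w*\sB_s\to\sE_w,&\qquad&\sE_{ws}*\sB_s\simeq\sE_w*\sB_s[-2],\\
&\nabla_w[-2]\to\nabla_w*\sB_s\to\nabla_{ws},&&\nabla_{ws}*\sB_s\simeq\nabla_w*\sB_s .
\end{aligned}
\end{equation}
The mirror images of these rules hold too. It follows that the $\sE_w$ with $w\in\Wa$ generate a monoidal subcategory $\cH^\circ$, which is also generated by the $\nabla_w$ with $w\in\Wa$. Therefore
\begin{equation}\label{e:blocks}
\cH=\bigoplus_{\omega\in\Omega}\cH^\circ*\sE_\omega .
\end{equation}

\section{Soergel bimodules}\label{s:soergel}
Equivariant cohomology vanishes on twisted sheaves, so we need a substitute for the constant sheaf. The idea of using such a substitute is due to Lusztig and Yun \cite{LY}, and to Li \cite{Li} for loop groups. We construct ours from \eqref{e:rules} alone.

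\subsection{A substitute for the constant sheaf}
Glue a t-structure on $\cH$ from the standard t-structures on the orbits, shifted so that $\cH^{\le0}$ is generated under extensions by the $\sE_w[i]$, and $\cH^{\ge0}$ by the $\nabla_w[-i]$, for $i\ge0$. Write $\mathrm H^i$ for its cohomology functors and $\cA$ for its heart.

By \eqref{e:rules}, the class of objects with all $\cF_w$ in degrees $\ge0$ is stable under $-*\sB_s$. By \eqref{e:triangles}, it is then stable under $-*\nabla_s$, and so it contains every $\nabla_w$. Thus the functors $\cF\mapsto\cF_w$ are t-exact, this class is $\cH^{\geq0}$, and $\cH^{\geq0}$ is closed under convolution. Consequently $\cF\odot\cG=\mathrm H^0(\cF*\cG)$ is a monoidal structure on $\cA$. For $u\in\Wa$ put
\[
\Theta_u=\mathrm H^0(\nabla_u).
\]
Then $\Hom(\cF,\Theta_u)=\cF_u^*$ for $\cF\in\cA$.

\begin{lemma}\label{l:theta}
\begin{enumerate}
\item[(i)] We have $\Theta_s\simeq\sB_s$ and $\Theta_u\odot\Theta_v\simeq\Theta_{u\star v}$, where $\star$ is the Demazure product. The functors $\Theta_u\odot-$ and $-\odot\Theta_u$ are exact.
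\item[(ii)] The stalk $(\Theta_u)_w$ has dimension one if $w\le u$, and is zero otherwise.
\item[(iii)] For $v\le u$, the space $\Hom(\Theta_u,\Theta_v)$ is a line, and its nonzero elements are surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
The triangles \eqref{e:triangles} show that $\sB_s=\Theta_s$ and that $\sB_s\to\one$ is surjective in $\cA$. For a reduced word $u=s_1\cdots s_n$ we have $\Theta_u\simeq\Theta_{s_1}\odot\dots\odot\Theta_{s_n}$. Also $\Theta_s\odot\Theta_s=\mathrm H^0(\nabla_s*\sB_s)\simeq\Theta_s$. This gives the product formula. Every object of $\cA$ is filtered by objects $\sE_w$, and $\sE_w*\sB_s$ lies in degree $0$ or $2$. Hence $\mathrm H^1(-*\sB_s)=0$ on $\cA$, and likewise on the other side. This proves (i).

By \eqref{e:rules} and exactness, for $w<ws$ the stalks of $\cF\odot\Theta_s$ at $w$ and at $ws$ both have the dimension of $\cF_w$. So (ii) follows by induction on $l(u)$.

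The Hom space in (iii) is dual to $(\Theta_u)_v$. Choose a reduced word for $v$ inside one for $u$, and apply $\Theta_s\to\one$ at the omitted letters. By exactness the result is a surjection.
\end{proof}

Fix nonzero maps $\eta_u:\Theta_u\to\one$, with $\eta_1=\mathrm{id}$. There are unique maps $\Theta_u\to\Theta_v$, for $v\le u$, and $\Theta_{u\star v}\to\Theta_u*\Theta_v$ compatible with them. For $\cF\in\cH^\circ$ define the graded $R$-bimodule
\[
\HH(\cF)=\varinjlim_u\Hom^\bullet(\Theta_u,\cF).
\]
The functor $\HH$ is cohomological. By Lemma \ref{l:theta}, $\HH(\nabla_w)$ is free of rank one on either side, generated by the map $\Theta_w\to\nabla_w$, and $\HH(\sB_s)=\End^\bullet(\sB_s)=R\otimes_{R^s}R$. Convolution of morphisms gives maps
\begin{equation}\label{e:lax}
\HH(\cF)\otimes_R\HH(\cG)\to\HH(\cF*\cG).
\end{equation}
They are associative, because a map $\Theta_{u\star v\star w}\to\Theta_u*\Theta_v*\Theta_w$ is determined by its composite with $\eta_u*\eta_v*\eta_w$.

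\begin{lemma}\label{l:monoidal}
The map \eqref{e:lax} is bijective for $\cG=\sB_s$.
\end{lemma}

\begin{proof}
Both sides are cohomological in $\cF$, so we may take $\cF=\nabla_w$. Suppose first that $w<ws$. The map $\HH(\nabla_w)\otimes_R\HH(\nabla_s)\to\HH(\nabla_{ws})$ sends the product of the generators to a map which is an isomorphism on $\mathrm H^0$. So it is bijective, and the second triangle in \eqref{e:triangles} gives the claim.

If $ws<w$, write $\nabla_w=\nabla_{ws}*\nabla_s$. By associativity and the first case, it suffices to treat $w=s$. Then $\nabla_s*\sB_s\simeq\sB_s$, and the product of the two generators of degree zero is nonzero, for the same reason as before. The target is generated in degree zero as a bimodule, so the map is onto. Both sides have the same graded dimension.
\end{proof}

\subsection{Full faithfulness}
The group $\Wa$ does not act faithfully on $R$, so we use Abe's refinement of Soergel bimodules \cite{Abe}. Let $\cQ$ be the fraction field of $R$. An object of the category $\cC$ is a graded $R$-bimodule $M$, free of finite rank on the left, with a decomposition $\cQ\otimes_RM=\bigoplus_{w\in\Wa}M^w$ into $\cQ$-subspaces such that $mf=w(f)m$ for $m\in M^w$ and $f\in R$. Morphisms are bimodule maps, of any degree, which preserve the decompositions. The tensor product over $R$ multiplies the labels $w$. Let $\cC_S$ be the full subcategory of tensor products of the objects $R\otimes_{R^s}R$, whose labels are $1$ and $s$. Let $\cB^\circ\subset\cH^\circ$ be the full subcategory of convolution products of the $\sB_s$, with graded Hom spaces.

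\begin{proposition}\label{p:soergel}
The functor $\HH$ induces a monoidal equivalence $\cB^\circ\simeq\cC_S$.
\end{proposition}

\begin{proof}
Call an object \emph{torsion} if a nonzero element of $R$ kills it under the left action. This class is closed under extensions and under convolution with the $\sE_w^{\pm1}$. The cone of $\sE_s\to\nabla_s$ is the cone of a root, so it is torsion. Hence there are maps with torsion cones from $\sE_w$ to $\nabla_w$, and from $\sE_w*\sE_v$ to a shift of $\sE_{wv}$; for the latter, use $\sE_s*\nabla_s\simeq\one[-2]$. The natural map
\[
\bigoplus_{w\in\Wa}\cQ\otimes_R\Hom^\bullet(\sE_w,\cF)\otimes_R\HH(\sE_w)\longrightarrow\cQ\otimes_R\HH(\cF),
\]
formed with the left actions, is therefore bijective for $\cF=\nabla_v$, and so for all $\cF\in\cH^\circ$. Let $\HH(\cF)^w$ be the image of the $w$-th summand. This decomposition is functorial, and \eqref{e:lax} multiplies the labels. By Lemma \ref{l:monoidal}, we obtain a monoidal functor $\cB^\circ\to\cC_S$, which is essentially surjective.

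The objects of $\cB^\circ$ have duals up to shift, and monoidal functors preserve duals. So it remains to show, for $\cF\in\cB^\circ$, that
\[
\Hom^\bullet(\one,\cF)\to\Hom_\cC(R,\HH(\cF))=\HH(\cF)\cap\HH(\cF)^1
\]
is bijective. By \eqref{e:rules}, $\cF$ is an iterated extension of even shifts of the $\nabla_w$, so its costalks are even and free over $R$. Let $i$ be the inclusion of the closed orbit $\bJ$, and let $\cF'$ be the cone of $i_*i^!\cF\to\cF$. It is an iterated extension of even shifts of the $\nabla_w$ with $w\ne1$. We get an exact sequence
\[
0\to\Hom^\bullet(\one,\cF)\to\HH(\cF)\to\HH(\cF')\to0,
\]
in which $\HH(\cF')$ is free and $\HH(\cF')^1=0$. The first term is thus exactly $\HH(\cF)\cap\HH(\cF)^1$.
\end{proof}

\section{The associator}\label{s:assoc}
Choose isomorphisms $\sE_\omega*\sE_{\omega'}\simeq\sE_{\omega\omega'}$ for $\omega,\omega'\in\Omega$. Their failure to be associative is a $3$-cocycle with values in $\Lambda^\times$.

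\begin{proposition}\label{p:assoc}
The class of this cocycle is that of $\kappa$, and its square is trivial.
\end{proposition}

For finite Hecke categories and tame characters, the sign $\epsilon$ below was found by Yun \cite{Yun}. We use homogeneous cochains throughout this section.

\subsection{Reduction to the normalizer}
Restriction to the loop group of $N$ is a functor $\res$ from ${}_x\cH_y$ to the category of $(\bT,\cL)$-bi-equivariant sheaves on that loop group. It sends $\sD_{xy}$ to $\one$ and $\delta_n$ to $\delta_n$. Restricting compactly supported cohomology from $\bG/\bJ_y$ to its closed subset $\tW$ gives maps
\[
\res(\cF*\cG)\to\res\cF*\res\cG
\]
which are compatible with associativity.

For generic $x,y,z\in A$, let $\varphi(x,y,z)\in R$ be the product of the gradients of those $a\in\Sigma$ which have signs $(+,-,+)$ at $(x,y,z)$. Let $e$ be the number of factors. The quotient
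\[
\epsilon(x,y,z,z')=\frac{\varphi(y,z,z')\,\varphi(x,y,z')}{\varphi(x,z,z')\,\varphi(x,y,z)}
\]
is a sign. Each wall for which the four points lie on alternating sides contributes $-1$, and the other walls contribute $1$.

By \eqref{e:EE} there is an isomorphism $\sD_{xz}[-2e]\simeq\sD_{xy}*\sD_{yz}$. Applying $\res$ gives a map $\one[-2e]\to\one$, that is, an element of $R$. We claim that it is a nonzero multiple of $\varphi(x,y,z)$. In the situation of Lemma \ref{l:wall}(i), the fiber of the convolution map is a point and the element is a unit. In the situation of Lemma \ref{l:wall}(ii), it is the map $H^\bullet_{c,T}(\mathbb A^1)\to H^\bullet_T(\{0\})$, which is a nonzero multiple of the gradient of the wall. By associativity these elements satisfy the cocycle identity up to scalars, as does $\varphi$. The claim now follows by the induction which proved \eqref{e:EE}.

Normalize the isomorphism so that the element is exactly $\varphi(x,y,z)$. This normalization is preserved by conjugation with the $\delta_{\dot\omega}$, and its failure to be associative is $\epsilon$. The isomorphisms have even degree, so passing from $\sD$ to $\sE$ introduces no signs.

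Next consider the $\delta_{\dot w}$. For $g_i\in\tW_\bmu$, let $\sigma_i(\alpha)=\pm1$ be the sign of $\alpha(\bar g_ix_0)$, where $\bar g_i$ is the linear part. By \cite[Lemma 2.1.A]{LS}, the section $w\mapsto\dot w$ has the $2$-cocycle
\begin{equation}\label{e:tits}
\theta(g_0,g_1,g_2)=\prod_{(\sigma_0(\alpha),\sigma_1(\alpha),\sigma_2(\alpha))=(+,-,+)}\alpha^\vee(-1).
\end{equation}
A preimage of $h\in\bT$ under the Lang isogeny trivializes $\cL_h$, and hence gives an isomorphism $\delta_h\simeq\one$. Let $\iota$ be a Lang preimage of $-1$ for the multiplicative group, and use the preimage $\alpha^\vee(\iota)$ of $\alpha^\vee(-1)$. Put $\xi=\iota^2\in\cO^\times$. The resulting isomorphisms $\delta_{\dot w}*\delta_{\dot v}\simeq\delta_{(wv)^\cdot}$ fail to be associative by $\bmu$ of the coboundary of the lifted cochain. This is the cocycle
\[
\tau=\prod\mu_\alpha(\xi),
\]
or its inverse, where the product is over the $\alpha$ with $(\sigma_0,\sigma_1,\sigma_2,\sigma_3)=(+,-,+,-)$. So the associator is the restriction of $\epsilon\tau^{\pm1}$ to $\Omega$, where $\epsilon$ is evaluated at the points $g_ix_0$.

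\begin{lemma}\label{l:quadratic}
If $\mu_\alpha$ has order two, then $\mu_\alpha(\xi)=(-1)^{r_\alpha+1}$.
\end{lemma}

\begin{proof}
Extend $\mu_\alpha$ to a quadratic character of $F^\times$. Its conductor $r_\alpha+1$ is the valuation of the discriminant of the associated extension. In characteristic two this is even, and $\xi=1$. Otherwise the extension is some $F(\sqrt b)$, and $r_\alpha+1\equiv v(b)\bmod2$. Since $F(\sqrt\xi)$ is the unramified quadratic extension, the Hilbert symbol $(\xi,b)$ is $(-1)^{v(b)}$.
\end{proof}

\subsection{Proof of Proposition \ref{p:assoc}}
On $\Omega$, only the roots outside $\Delta_H$ contribute to $\epsilon$ and $\tau$. For such a pair $\pm\alpha$, let $\epsilon_\alpha$ and $\tau_\alpha$ be its contributions, regarded as cocycles on all of $\tW_\bmu$. Put $n_i=\alpha(g_i\cdot0)$. Define a third cocycle $\beta_\alpha$ to be $(-1)^{n_3-n_2}$ if $\sigma_0,\sigma_1,\sigma_2$ alternate, and $1$ otherwise. We claim that
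\begin{equation}\label{e:claim}
\prod_{\pm\alpha\notin\Delta_H}\epsilon_\alpha\tau_\alpha^{\pm1}\beta_\alpha\quad\text{is a coboundary on }\tW_\bmu .
\end{equation}
The group $\tW_\bmu$ permutes the factors. So it suffices to write each factor as the coboundary of a cochain invariant under the stabilizer $\Gamma$ of $\{\pm\alpha\}$; we can then translate this cochain over the orbit of $\{\pm\alpha\}$ and multiply.

The factor depends only on the triples $(\alpha(g_ix_0),\sigma_i,n_i)$. The group $\Gamma$ acts on such triples through the infinite dihedral group $D$ generated by the reflections
\[
\rho_m(h,\sigma,n)=(m-h,-\sigma,m-n),\qquad m\in\bZ .
\]
If no element of $\Gamma$ sends $\alpha$ to $-\alpha$, then the class comes from the group of translations, and $H^3(\bZ,\Lambda^\times)=0$. Otherwise $\mu_\alpha$ has order two, and the class comes from $H^3(D,\Lambda^\times)$. As $D=\bZ/2*\bZ/2$, it is detected on the reflections. Its restriction to $\rho_m$ is its value on a quadruple $(y,\rho_my,y,\rho_my)$. There $\epsilon_\alpha=-1$ exactly when $m/2$ lies on a wall, that is, when $m\equiv r_\alpha\bmod2$. Using Lemma \ref{l:quadratic}, we find
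\[
\epsilon_\alpha=(-1)^{m+r_\alpha+1},\qquad\tau_\alpha=(-1)^{r_\alpha+1},\qquad\beta_\alpha=(-1)^m .
\]
The product is $1$, which proves \eqref{e:claim}.

The associator is therefore cohomologous to the $\pm1$-valued cocycle
\[
\prod_{\pm\alpha\notin\Delta_H}\beta_\alpha=\bigl\langle g_3\cdot0-g_2\cdot0,\ (\check\theta_G/\check\theta_H)(g_0,g_1,g_2)\bigr\rangle .
\]
Here $\check\theta_G$ and $\check\theta_H$ are the $\hT$-valued cocycles on $W_\bmu$ given by \eqref{e:tits} for the dual root systems of $\Delta$ and $\Delta_H$.

Consider the extension $N_{\hH}(\hT)$ of $W_\bmu$ by $\hT$. The Tits lifts for $\hG$ give it the cocycle $\check\theta_G$. A second section sends $wc\in W_H\rtimes C$ to the Tits lift of $w$ for $\hH^\circ$ times a pinning-preserving lift of $c$. Since pinned automorphisms permute Tits lifts, this section has the cocycle $\check\theta_H\zeta$. So $\check\theta_G/\check\theta_H$ is cohomologous to $\zeta$. Substituting $\zeta$ in the last display and restricting to $\Omega$ gives \eqref{e:kappa}. \qed

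\section{Satake equivalences and central families}

\subsection{Proof of Theorem \ref{t:hecke}}
Let $\cB$ be the graded monoidal category of words in the $\sB_s$ and the $\sE_\omega$. We first determine $\cB$, then the action of Frobenius on it, and then recover $\cH$.

Conjugation by $\sE_\omega$ permutes the $\sE_w$ and the $\nabla_w$. So it preserves the t-structure of \S\ref{s:soergel}, and it carries $(\Theta_u,\eta_u)$ to the pair indexed by $\omega u\omega^{-1}$, by a unique isomorphism. In particular it permutes the $\sB_s$. It also induces isomorphisms $\HH(\cF)\simeq\HH(\sE_\omega*\cF*\sE_\omega^{-1})$, which are $\omega$-semilinear on both sides and conjugate the labels by $\omega$. By uniqueness they are compatible with \eqref{e:lax} and with composition in $\Omega$. Thus $\HH$ identifies the conjugation action of $\Omega$ on $\cB^\circ$ with the evident action on $\cC_S$. By \eqref{e:blocks} and Propositions \ref{p:soergel} and \ref{p:assoc},
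\begin{equation}\label{e:B}
\cB\simeq(\cC_S\rtimes\Omega)^\kappa .
\end{equation}

Apply \S\S\ref{s:walls}--\ref{s:soergel} also to the group $H$ over $\Fq(\!(t)\!)$, with the trivial character. In $\cH(\tH)$, the objects $\sE_\omega$ are the constant sheaves on the components of the normalizer of the Iwahori subgroup, so their associator is trivial. Hence the category of words in $\cH(\tH)^\kappa$ is again given by the right side of \eqref{e:B}.

Give $\Theta_u$ the Weil structure for which $\eta_u$ is invariant. Then $\HH$ and \eqref{e:lax} commute with Frobenius, which acts on the part of degree $2i$ of $R\otimes_{R^s}R$ by $q^i$. It therefore acts by $q^i$ on the morphisms of degree $2i$ in $\cB^\circ$, and there are no morphisms of odd degree.

Fix $q^{1/2}$, and give $\sE_{xy}$ the Tate twist $m(x,y)/2$. The isomorphisms normalized by $\varphi$ are then invariant. So Frobenius multiplies our isomorphism $\sE_\omega*\sE_{\omega'}\simeq\sE_{\omega\omega'}$ by the sign $\bmu(\theta(1,\omega,\omega\omega'))$. Let $n(\omega)$ be the number of positive roots with $\mu_\alpha(-1)=-1$ which $\bar\omega^{-1}$ makes negative. By \eqref{e:tits}, this sign is the coboundary of $\omega\mapsto\sqrt{-1}^{\,n(\omega)}$. After rescaling the Weil structures of the $\sE_\omega$, Frobenius thus acts by $q^i$ on all morphisms of degree $2i$ in $\cB$. The same holds for $\cH(\tH)^\kappa$. So the equivalence between the two categories of words commutes with Frobenius.

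We now use the standard argument that purity implies formality; compare \cite[Appendix B]{BY} and \cite{CH}. Consider bounded below complexes with an automorphism, such that $H^j$ is finite-dimensional and has only the eigenvalue $q^{j/2}$. They form a symmetric monoidal $\infty$-category. Decomposition by generalized eigenvalues is a symmetric monoidal functor from it to graded complexes. It lands in the objects whose $j$-th piece is concentrated in degree $j$, and these form an ordinary category. Consequently the forgetful functor to complexes is equivalent, as a symmetric monoidal functor, to $\bigoplus_jH^j[-j]$.

The full monoidal subcategory of $\cH$ on the words is enriched in such complexes. By change of enrichment, it is monoidally equivalent to its cohomology category $\cB$. The words generate $\cH$, by \eqref{e:triangles}, and $\cH$ is idempotent complete. So $\cH$ is the category of perfect modules over $\cB$, with Day convolution. The same applies to $\cH(\tH)^\kappa$, and we obtain the monoidal equivalence.

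It preserves the $\sE_\omega$ and the maps $\sB_s\to\one$, hence every $\sE_w$. On both sides, the nonpositive part of the perverse t-structure is generated under extensions by the $\sE_w[l(w)+i]$ with $i\ge0$. So the equivalence is t-exact. It matches the $\IC_w$, which are the simple quotients of the $\pH^0(\sE_w[l(w)])$. By the decomposition theorem for $\tH$, the semisimple complexes are the summands of sums of shifts of words. This gives the statement about Frobenius. \qed

\subsection{Proof of Theorem \ref{t:satake}}
We use the following form of the geometric Satake equivalence \cite{MV}, \cite[\S4 and Appendix]{Zhu15}. The spherical perverse sheaves on the affine Grassmannian of $H$ form a monoidal category equivalent to $\Rep(\hH^\circ)$. The grading by components is the grading by central characters. Pinned automorphisms of $H$ act through the corresponding pinned automorphisms of $\hH^\circ$. After choosing $q^{1/2}$, Frobenius acts trivially.

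Pullback to the affine flag variety, shifted by $\nu$, identifies the spherical perverse sheaves for $\tH$ with the subcategory $\cS(\tH)\subset\cH(\tH)$ defined like $\cS$. The convolution of two such pullbacks is the pullback of the spherical convolution, tensored with $H^\bullet(H/B_H)[\nu]$. Its perverse cohomology lies in degrees $[-\nu,\nu]$, and the top one is the pullback of the spherical convolution. So $(\cS(\tH),\circledast)$ is the crossed product of $\Rep(\hH^\circ)$ by the pinned action of $C$. By Theorem \ref{t:hecke}, $\cS$ is this category with its associator multiplied by $\kappa$.

In a crossed product, the associator of the objects $V_1\boxtimes c_1$, $V_2\boxtimes c_2$, $V_3\boxtimes c_3$ is given by the constraint $c_1(c_2V_3)\simeq(c_1c_2)V_3$. By \eqref{e:kappa}, twisting by $\kappa$ multiplies this constraint by the action of the central element $\zeta(c_1,c_2)$. This is precisely the action of $C$ defined by the extension $\hH$. The choice between $\zeta$ and $\zeta^{-1}$ is immaterial, since the class of $\kappa^2$ is trivial.

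Finally, the objects $\IC_{w_0c}$ correspond to $\Lambda\boxtimes c$, and their sum is the group algebra of $C$. Its left modules are identified with $\Rep(\hH^\circ)$. Its bimodules are then the $C$-equivariant objects of $\Rep(\hH^\circ)$, that is, the representations of $\hH$. \qed

\subsection{Proof of Theorem \ref{t:central}}
Put $\sP_{xy}=\sD_{xy}[d(x,y)]$ and $\sP_w=\sE_w[l(w)]$. Convolution with $\sP_{xy}$ is a shifted pullback along one affine space bundle, followed by a $!$-pushforward along another. By Artin's theorem it is left t-exact for the perverse t-structures. If no $H$-wall separates $x$ and $y$, its inverse has the same form, so it is a t-exact equivalence.

\begin{lemma}\label{l:ray}
Let $\cK\in\cW$ be a simple perverse sheaf. There is a ray from $x_0$, parallel to no wall, such that $\pH^0(\cK*\sP_{x_0y})\neq0$ for all generic $y$ on it.
\end{lemma}

\begin{proof}
After a left translation, the generic point of the support of $\cK$ lies in $\bI_z\bI_{x_0}$ for some generic $z$. Perturb $z$ and continue the line from $z$ through $x_0$. We may assume that it is parallel to no wall, and that it meets the walls and the hyperplanes $\alpha\in\bZ$ one at a time. For $y$ on this ray put $Y_y=\bI_z\bI_y$ and $\cK_y=\cK*\sP_{x_0y}$. We show by induction that $\cK_y$ is supported on $\overline{Y_y}$, and that its restriction to $Y_y$ is perverse and nonzero.

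Let $y$ and $y'$ lie just before and just after a hyperplane with gradient $\alpha$. Then $\cK_{y'}=\cK_y*\sP_{yy'}$. By the Bruhat decomposition, $\overline{Y_y}\,\bI_{y'}\subseteq\overline{Y_{y'}}$ and $\overline{Y_y}\cap Y_{y'}=Y_y$.

If $r_\alpha>0$, then $\bJ_y$ and $\bJ_{y'}$ both lie in $\bI_{y'}$. Convolution with $\sP_{yy'}$ is then a t-exact equivalence which respects the right $\bI_{y'}$-stable subsets, and the claim persists.

If $r_\alpha=0$, then for $g\in Y_{y'}$ the affine line $g\bJ_{y'}\bJ_y/\bJ_y$ maps bijectively to $g\bI_{y'}\bI_y/\bI_y$. It meets $\overline{Y_y}$ in exactly one point, which lies in $Y_y$. Hence $Y_y/(\bJ_y\cap\bJ_{y'})\to Y_{y'}/\bJ_{y'}$ is a bijection of smooth perfect varieties. The restriction of $\cK_{y'}$ to $Y_{y'}$ is thus the shifted pullback of $\cK_y|_{Y_y}$ along an $\mathbb A^1$-bundle.
\end{proof}

We now prove (i). The cocycle $\kappa$ is trivial on $\pi_1(H)$, so Theorem \ref{t:hecke} embeds the Iwahori--Hecke category of $H$ monoidally into $\cH$. Let $\cZ$ be the composite of this embedding with Gaitsgory's monoidal functor \cite{Gai}. By \cite{Gai}, $\cZ(V)$ commutes with $\sP_u$ for $u\in\Wa$, and $\IC_{w_0}*\cZ(V)$ is the object of $\cS$ attached to $V$. By \cite{AB}, $\cZ(V)$ has a filtration by Wakimoto sheaves. Consequently there is a translation $\lambda\in\Wa$ such that $\cZ(V)*\sP_\lambda$ is an iterated extension of objects $\sP_w$. It follows that convolution with $\cZ(V)*\sP_w$ is left t-exact whenever
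\begin{equation}\label{e:factor}
w=u\lambda u'\quad\text{with}\quad u,u'\in\Wa,\qquad l(w)=l(u)+l(\lambda)+l(u').
\end{equation}

Let $\cF\in\cW$ be perverse. Suppose that the lowest perverse cohomology of $\cF*\cZ(V)$ is in degree $i<0$, and let $\cK$ be a simple subobject of it. Take the ray of Lemma \ref{l:ray}, and let $\mathfrak c$ be the Weyl chamber of $H$ containing its direction. Choose $u\in\Wa$ such that $\bar u\lambda\in\overline{\mathfrak c}$ and $ux_0-x_0\in\mathfrak c$. Let $y$ be far out on the ray, and let $w\in\Wa$ satisfy $y\in wA$. Every root of $H$ which is positive on $\mathfrak c$ weakly increases along $x_0,\ ux_0,\ u\lambda x_0,\ y$, so \eqref{e:factor} holds.

By \eqref{e:EE}, convolution with $\sP_w$ differs from convolution with $\sP_{x_0y}$ by a t-exact equivalence. Left exactness now gives
\[
0\ne\pH^0(\cK*\sP_w)\hookrightarrow\pH^i(\cF*\cZ(V)*\sP_w)=0,
\]
a contradiction. So $-*\cZ(V)$ is left t-exact for every $V$. Its right adjoint is $-*\cZ(V^*)$, so it is also right t-exact.

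For (ii), choose $y$ near $0$ on which the roots of $L$ vanish and the other positive roots are positive. Lemma \ref{l:comm} for $y$ shows that $L(\cO)$ normalizes the intersections of $J$ with the unipotent radicals of the standard parabolic subgroup of $L$ and of its opposite. Hence $K$ is a group, and $\bK/\bJ$ is the flag variety of $L$. The proof of Lemma \ref{l:wall}(iii), with the simply connected cover of $[L,L]$ in place of $\mathrm{SL}_2$, extends $\cM$ to $\bK$. This extension, shifted by $\nu$, is $\IC_{w_0}$.

As $\bK$ is connected, the $\bK$-bi-equivariant perverse sheaves form a full subcategory of the heart of $\cH$, closed under subquotients. A simple object $\IC_w$ belongs to it exactly when it is a summand of a shift of $\IC_{w_0}*\IC_w*\IC_{w_0}$. By Theorem \ref{t:hecke}, this means that $\IC_w\in\cS$. There are no nontrivial extensions between these objects, as is the case for $L$. So the subcategory is $\cS$.

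Let $\cF\in\cW$ be a right $\bK$-equivariant perverse sheaf, and let $\cG=\IC_{w_0}*\cZ(V)$. The convolution $\cF*\cG$ over $\bJ$ is an iterated extension of the objects
\[
(\cF*_{\bK}\cG)\otimes H^{2j}(L/B_L)[\nu-2j],\qquad 0\le j\le\nu .
\]
Hence $\cF*_\bK\cG$ is perverse if and only if $\cF*\cG$ lies in perverse degrees $[-\nu,\nu]$, and in that case it equals $\pH^\nu(\cF*\cG)$. This bound holds for $\cF*\IC_{w_0}$, and so it holds for $\cF*\cG$ by (i). Thus $\cS$ acts on the right $\bK$-equivariant perverse sheaves, and on $\cS$ itself $*_\bK$ is $\circledast$. Theorems \ref{t:hecke} and \ref{t:satake} now give the equivalence with $\Rep(\check L)$ and the triviality of Frobenius.

Finally, by Proposition \ref{p:intertwine} and triangularity, the trace functions of the simple objects of $\cS$ form a basis of the Hecke algebra of $(K,\mu)$. This algebra is therefore $K_0(\Rep(\check L))\otimes\Lambda=\Lambda[\hT/W_\bmu]$. \qed

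\end{document}
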